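# Optimal-rate Gibbs sampling in polynomial time, with a polynomial bound for the zeros of Abelian integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Holzmüller and Bach asked whether a Gibbs distribution with a $C^m$ potential on $[0,1]^d$ can be sampled at the optimal rate $\|f\|_{C^m}n^{-m/d}$ in time polynomial in $n$, with an exponent independent of $m$ and $d$. We show that it can, at every temperature, and likewise for the log-partition function. The sampler is a multimodal Laplace mixture whose local models are polynomials of higher degree. We compute its weights using a new uniform bound on the coefficients of Picard–Fuchs equations. The same bound improves the estimate in the infinitesimal Hilbert sixteenth problem from doubly exponential to polynomial.

## 1. Previous work and results

For $f\in C^m([0,1]^d)$ put
$$L_f=\log\int e^f,\qquad \pi_f=e^{f-L_f},\qquad B=\max_{|\alpha|\le m}\|\partial^\alpha f\|_\infty .$$
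Low temperature corresponds to large $B$. For an estimate $\hat L$ and a sampler with density $\hat\pi$, let
$$\mathrm{err}=|\hat L-L_f|+\|\log(\hat\pi/\pi_f)\|_\infty .$$
The second term dominates the total variation distance.

Holzmüller and Bach [8] proved that, with $n$ deterministic evaluation points, the optimal worst-case size of each term is $\Theta_{m,d}(Bn^{-m/d})$. They asked for an algorithm that

1. comes close to this rate;
2. runs in time $O(n^k)$ with $k$ independent of $m,d$, polynomially in $m,d$ and independently of $B$;
3. ideally knows neither $m$ nor $B$.

Their optimal-rate algorithm takes time $O(n^m)$. They also showed that a sum-of-squares approach, which is nearly optimal for optimization, cannot beat $Bn^{-2/d}$ at intermediate temperatures. The sampler of [10] has a rate close to $n^{-m/d}$, but without control of the dependence on $B$.

We count bit operations. The oracle returns floating-point values of $f$ to the requested relative precision. The following have unit cost: an oracle call, an operation on a floating-point exponent, a coin toss with given log-odds, and a uniform draw from a box. Constants $C$ and $O(\cdot)$ in theorems are absolute.

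**Theorem 1.**

(a) Given $d,m$ and $n\ge m^d$, but not $B$, an algorithm using at most $n$ fixed evaluation points achieves
$$\mathrm{err}\le (Cd^2)^m\,B\,n^{-m/d}.$$
Put $T=m^{O(d)}(d\log 4n)^{O(1)}$. Preprocessing, including the computation of $\hat L$, costs $nT$, and each sample costs $T$. Thus the time is $(2dn)^{O(1)}$, and it is nearly linear in $n$ for fixed $m,d$.

(b) Given only $d$ and $n\ge1$, an algorithm using at most $n$ fixed points runs in time $(2dn)^{O(1)}$ and achieves $\mathrm{err}\le C_{m,d}\|f\|_{C^m}n^{-m/d}$ for all $m\geq1$ simultaneously.

Part (b) meets all three requirements. For fixed $m,d$, part (a) lowers the cost of error $\varepsilon$ from $(B/\varepsilon)^d$ to $(B/\varepsilon)^{d/m}$, up to logarithms.

The construction follows the idea of Egéa, Gu, Rudolf and Sprungk [6]. They approximate a concentrated multimodal density by a mixture of exponentiated local Taylor models, each weighted by its integral, and control the density ratio by the Taylor remainder. Their models are quadratics at known nondegenerate modes. We use models of degree $m-1$ on all cells of a grid, which requires no assumption on the modes. The difficulty is to replace the Gaussian integral formula.

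**Theorem 2.** Let $D\ge2$, and let $P\in\mathbb Q[x_1,\dots,x_d]$ have degree less than $D$ and coefficients of bit size at most $\tau$. Then $\log\int_{[0,1]^d}e^P$ can be computed deterministically to within $2^{-p}$ in $D^{O(d)}(\tau+p)^{O(1)}$ bit operations.

We solve a Picard–Fuchs equation numerically, as Lairez, Mezzarobba and Safey El Din [9] do for volumes. Their bit complexity bound concerns a fixed input as $p\to\infty$. Uniformity in the input comes from Theorem 4 below, which has a second consequence.

**Theorem 3.** Let $H$ be a real polynomial and $\omega$ a real polynomial 1-form on the plane, both of degree less than $D$. The Abelian integrals $\oint_{o(t)}\omega$, over all continuous families of nonsingular ovals $o(t)\subset\{H=t\}$, have in total at most $D^{O(1)}$ isolated zeros, counted with multiplicity.

Varchenko and Khovanskii proved that a uniform bound exists. The best explicit bound was $2^{2^{\mathrm{poly}(D)}}$, due to Binyamini, Novikov and Yakovenko [3]; Binyamini and Dor [2] made it linear in $\deg\omega$. The uniform bound for limit cycles announced in [12] is ineffective.

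We do not compute the absolute exponents, and we do not claim that the algorithms are practical.

## 2. A uniform bound for Picard–Fuchs equations

Let $\Sigma\subset\mathbb C$ be finite with at least two points. Put $U=\mathbb C\setminus\Sigma$ and $\rho(z)=\operatorname{dist}(z,\Sigma)$. Write $\mathbb D(z,t)$ for an open disc. Let $\lambda|dz|$ be the hyperbolic metric of $U$. Then
$$\Delta\log\lambda=\lambda^2,\qquad \lambda\le2/\rho,\qquad|\nabla\log\lambda|\le4/\rho. \tag{1}$$
The inequalities follow by applying the Schwarz lemma and Bieberbach's inequality to a local inverse of the universal covering map.

Call a local system on $U$ *of Hodge type* if each irreducible subquotient underlies a polarized complex variation of Hodge structure. This class is closed under subobjects, quotients, extensions and duals. We use two known facts.

**(H1)** The cohomology of a smooth projective family over $U$ is of Hodge type [5, §§1.12–1.13].

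**(H2)** For a polarized complex variation of rank $r$, the Higgs field $\theta\,dz$ satisfies $\Delta\log\|\theta\|^2\ge cr^{-3}\|\theta\|^2$ where it is nonzero. Hence $\|\theta\|\le Cr^{3/2}\lambda$ by Ahlfors's lemma. The Hodge norm of a flat section $\gamma$ satisfies
$$\partial_z\|\gamma\|^2=-2\langle\theta\gamma,\gamma\rangle,\qquad \partial_z\partial_{\bar z}\|\gamma\|^2=2\|\theta\gamma\|^2+2\|\theta^*\gamma\|^2 .$$
See [14], and [13] for the dependence on $r$.

**Definition.** A *Hodge space of size $N$* is a nonzero monodromy-invariant space $W$ of multivalued holomorphic functions on $U$ such that:

- $\dim W\le N$ and $|\Sigma|\le N$;
- in sectors, every branch is $O(|z-\sigma|^{-N})$ at each $\sigma\in\Sigma$ and $O(|z|^N)$ at infinity, with arbitrary implied constants;
- the local system $W$ is of Hodge type.

Write $X\lesssim Y$ for $X\le CN^CY$ with $C$ absolute.

**Theorem 4.** Let $\mathcal L=\partial^r+\sum_{k=1}^r a_k\partial^{r-k}$ be the operator whose solution space is a Hodge space $W$ of size $N$. The $a_k$ are rational, their set $S$ of poles has $|S|\lesssim1$, and there is $1\le\Lambda\lesssim1$ with
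$$|a_k(z)|\le\big(\Lambda/\operatorname{dist}(z,S)\big)^k .$$

The bound does not depend on the position of the singularities. The proof uses associated curves in the sense of Ahlfors and Weyl, and the curvature correction of Cornalba and Griffiths [4].

*Proof. Step 1: subharmonic functions of small mass.* Fix a composition series $0=V_0\subset\dots\subset V_s=W$, and give each $E_j=V_j/V_{j-1}$ a Hodge metric. Write $k=\dim V_{j-1}+l$ with $1\le l\le\dim E_j$. Call a nonzero wedge $\gamma=g_1\wedge\dots\wedge g_k$ *adapted* if $V_{j-1}\subset\operatorname{span}(g_i)\subset V_j$.

An adapted wedge is a flat section of $\det E_1\otimes\dots\otimes\det E_{j-1}\otimes\bigwedge^lE_j$. The Higgs field of this variation has operator norm at most $l$ times that of $E_j$. So (H2) gives $\kappa\lesssim1$ with
$$|\nabla\log\|\gamma\||\le\kappa\lambda,\qquad \Delta\log\|\gamma\|\le\kappa\lambda^2. \tag{2}$$

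Let $\mathrm{Wr}_\gamma$ be the Wronskian of $g_1,\dots,g_k$, and set
$$u_k(z)=\max_{\gamma\text{ adapted}}\log\frac{|\mathrm{Wr}_\gamma(z)|}{\|\gamma\|_z}.$$
Up to scalars, the adapted wedges form a compact monodromy-invariant family. Hence $u_k$ is single-valued and $e^{u_k}$ is continuous. By (1) and (2), $u_k+\kappa\log\lambda$ is subharmonic.

Cauchy's estimates bound the growth of the Wronskians in sectors. Integrating (2) along rays bounds the decay of $\|\gamma\|$. Thus, for some $b\lesssim1$, the function $u_k+\kappa\log\lambda$ is at most $b\log|z-\sigma|^{-1}+O(1)$ near $\sigma$ and at most $b\log|z|+O(1)$ near infinity. Therefore
$$v_k=u_k+\kappa\log\lambda+b\sum_{\sigma\in\Sigma}\log|z-\sigma|$$
extends subharmonically to $\mathbb C$, with $v_k\le b(N+1)\log|z|+O(1)$ at infinity. Its Riesz measure $\mu_k$ has mass at most $b(N+1)$. Hadamard's representation [7, Ch. 4] gives, whenever $v_k(z_0)>-\infty$,
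$$v_k(z)-v_k(z_0)=\int\log\Big|\frac{z-w}{z_0-w}\Big|\,d\mu_k(w)\le|z-z_0|\,\Psi(z_0). \tag{3}$$
Here $\Psi(z)=\int|z-w|^{-1}d\mu(w)$ and $\mu=\sum_k\mu_k+\sum_\sigma\delta_\sigma$. Note that $\mu(\mathbb C)\lesssim1$ and $\Psi\ge1/\rho$.

*Step 2: an extremal basis.* Fix $z_0\in U$ such that $\Psi(z_0)<\infty$ and no $V_j$ has vanishing Wronskian at $z_0$. This excludes a null set. We construct one basis $g_1,\dots,g_r$ such that every $\gamma_k=g_1\wedge\dots\wedge g_k$ attains $u_k(z_0)$.

Put $a=\dim V_{j-1}$. Identify $E_j$ with the functions in $V_j$ that vanish at $z_0$ to order at least $a$. The functionals $g\mapsto g^{(a+i)}(z_0)$, $0\le i<\dim E_j$, are independent on this space. Take their Riesz representatives for the Hodge metric at $z_0$ as the $j$-th block of the basis.

The Wronskian matrix of an adapted wedge at $z_0$ is block triangular. The determinant of its last block is the inner product, in $\bigwedge^lE_j$, with the wedge of the first $l$ representatives. Extremality follows from Cauchy–Schwarz.

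Let $w_k=\mathrm{Wr}_{\gamma_k}$ and $w_0=1$. By extremality and (1)–(3), for $|z-z_0|\le\rho(z_0)/2$,
$$\log\Big|\frac{w_k(z)}{w_k(z_0)}\Big|\le u_k(z)-u_k(z_0)+\log\frac{\|\gamma_k\|_z}{\|\gamma_k\|_{z_0}}\lesssim\Psi(z_0)|z-z_0|.$$
So $|w_k|\le2|w_k(z_0)|$ on a disc $\mathbb D(z_0,12t)\subset U$ with $1/t\lesssim\Psi(z_0)$. The Schwarz lemma gives $|w_k/w_k(z_0)-1|\le\frac12$ on $\mathbb D(z_0,2t)$. Hence $|w_k'/w_k|\le1/t$ on $\mathbb D(z_0,t)$.

For any basis we have the Frobenius factorization
$$\mathcal L=(\partial-b_r)\cdots(\partial-b_1),\qquad b_k=\big(\log(w_k/w_{k-1})\big)'. \tag{4}$$
Give $b_j^{(i)}$ weight $i+1$. Expanding (4) expresses $a_k$ as a signed sum of at most $r^{2k}$ monomials of weight $k$. By Cauchy's estimates, each has modulus at most $k!(2/t)^k$ at $z_0$. The operator does not depend on the basis, so
$$|a_k|^{1/k}\lesssim\Psi\quad\text{almost everywhere.}$$

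*Step 3: averaging.* The $a_k$ are single-valued. Their singularities lie in $\Sigma$ or at zeros of the full Wronskian, and each such zero is an atom of $\mu_r$ of mass at least 1. So the set $S$ of non-removable singularities has $|S|\lesssim1$.

On a disc $\mathbb D(z,R)$ missing $S$, the function $|a_k|^{1/k}$ is subharmonic, while the mean of $\Psi$ is at most $2\mu(\mathbb C)/R$. This proves the bound. The bound shows that $a_k\prod_{s\in S}(z-s)^k$ is a polynomial of degree at most $k|S|$. ∎

**Corollary 5.** For a solution $g$ of $\mathcal L$, put $J_tg=\max_{i<r}t^i|g^{(i)}|$.

(a) Along a path of length $\ell$ on which $\operatorname{dist}(\cdot,S)\ge2\Lambda t$, the quantity $J_tg$ changes by a factor of at most $e^{\ell/t}$.

(b) If $g\ne0$ is $O(|z|^{-T})$ in sectors at infinity, then $T\le6\Lambda$.

*Proof.* The vector $(t^ig^{(i)})_{i<r}$ solves a system of norm at most $1/t$, because $\sum|a_k|t^k\le1$. Gronwall's lemma gives (a). For large $R$ and $t=R/(4\Lambda)$, (a) gives $J_{2t}g(2R)\ge e^{-4\Lambda}J_tg(R)$. Iterating and comparing with Cauchy's estimates gives $T\log2\le4\Lambda$. ∎

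## 3. Periods form Hodge spaces

Let $Q=P+\delta\sum_ix_i^D$, with $\deg P<D$, $D\ge2$ and $\delta\ne0$. Put $Z_z=\{Q=z\}\subset\mathbb C^d$ and $Y=\{\prod_ix_i(x_i-1)=0\}$.

A *flat* is one of the $3^d$ affine subspaces obtained by fixing some coordinates, possibly none, to 0 or 1. Let $\Sigma$ consist of $0$, $1$ and the critical values of $Q$ on all flats. By Bézout's theorem, $|\Sigma|\le(D+1)^d+2$.

**Proposition 6.** Let $v$ be a polynomial of degree at most $D$. The groups $H_d(\mathbb C^d\setminus Z_z,\,Y\setminus Z_z;\mathbb C)$ form a local system on $U$. The periods
$$g(z)=\int_{\Gamma(z)}\frac{v\,dx}{z-Q}$$
over its flat sections $\Gamma$ form a Hodge space of size $D^{O(d)}$, unless they all vanish.

*Proof. Topology.* Consider the arrangement in $\mathbb P^d$ formed by $\bar Y$ and the hyperplane at infinity. For $z\in U$, the closure $\bar Z_z$ is smooth and transversal to every stratum. In $\mathbb C^d$ this follows from the definition of $\Sigma$. At infinity, the closed strata are coordinate subspaces, on which $\bar Z_z$ cuts out Fermat hypersurfaces. Thom's first isotopy lemma gives local triviality over $U$, compatibly with the strata.

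Locally a flat section is represented by a fixed relative cycle. The integrand is closed and vanishes on $Y$, so $g$ is well defined and holomorphic.

The sequence of the pair and the Mayer–Vietoris and Gysin sequences build our local system from subquotients of constant systems and of the homology of $\bar Z_z$ intersected with closed strata. There are $2^{O(d)}$ contributions. Each intersection is a smooth projective hypersurface with total Betti number $D^{O(d)}$. So the rank is $D^{O(d)}$, and (H1) shows that the system is of Hodge type. The period space is a quotient of it.

*Growth.* In this part multiplicative constants may depend on $Q,v,\Gamma$; only exponents matter. Identify $\mathbb C^d\setminus Z_z$ with $X_z=\{(x,y):y(z-Q(x))=1\}$. The form becomes $vy\,dx$.

The function $\psi=|x|^2+|y|^2$ is proper on $X_z$. Over each flat it has finitely many critical values, by the semialgebraic Sard theorem. Let $R(z)$ be one plus the largest of these. A partition of unity gives a vector field on $\{\psi\ge R(z)\}$ that is tangent to the flats and decreases $\psi$ at unit speed. So $X_z$ deformation retracts onto $K_z=\{\psi\le R(z)\}$, compatibly with $Y$.

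The critical points satisfy $\bar x_i+y^2\bar y\,\partial_iQ=0$ for the free indices $i$. Quantifier elimination with $O(d)$ bound variables and three free real variables [1, Ch. 14] describes the pairs $(z,\text{critical value})$ using $D^{O(d)}$ polynomials of degree $D^{O(d)}$. This set has empty interior. Hence $(\operatorname{Re}z,\operatorname{Im}z,R(z))$ satisfies a nonzero polynomial equation of degree $E\le D^{O(d)}$. If $q(\operatorname{Re}z,\operatorname{Im}z)$ is its leading coefficient in the last variable, then
$$R(z)\le C(1+|z|)^E/|q(z)|.$$

By Hardt's triviality theorem [1, Ch. 5], a sector splits into finitely many connected pieces over which the pair $(K_z,K_z\cap Y)$ is semialgebraically trivial. On each piece, a branch of $\Gamma$ is a fixed linear combination of simplices moving in a semialgebraic family. The Cauchy–Crofton formula bounds their volumes by $CR(z)^{d/2}$ [16, Ch. 5]. Thus $|g|\le CR^{D+d}$ in the sector.

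The mean of $\log|q|$ over $\mathbb D(z,t)$, for $t\le1$, is at least $E\log t-C$. Indeed, the top coefficients of $q(z+t\,\cdot)$ are $t^{\deg q}$ times those of $q$, and Remez's inequality applies. Apply the sub-mean inequality to $\log|g|$ with $t=\min(1,\rho(z)/2)$. This gives the required growth, with exponent $O(E(D+d))$. ∎

## 4. Proof of Theorem 2

Here "polynomial" means polynomial in $D^d,\tau,p$.

**Normalization.** Let $\delta=2^{-p-1}/d$ and $Q=P+\delta\sum x_i^D-M$, with $M$ rational and $-2\le\max_{[0,1]^d}Q\le-1$. We find $M$ by bisection. Indeed, a polynomial $A$ reaches a value at least $t$ on the cube exactly when
$$\big(A(y_1^2,\dots,y_d^2)-t-s^2\big)^2+\sum_i(y_i^2+w_i^2-1)^2=0$$
has a real solution. This is decidable in polynomial time [1, Ch. 13].

Choose an integer $K\ge2$ of polynomial bit size that bounds $|Q|$ and $\sum|\partial_iQ|$ on the cube. Then $\int e^Q\ge e^{-3}K^{-d}$. The perturbation changes the logarithm of the integral by at most $2^{-p-1}$. So it suffices to compute $\int e^Q$ with absolute error $2^{-q}$ for a polynomial $q$.

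**Moments.** We compute $c_k=\int Q^k$ for $k\le T$ exactly, in time polynomial also in $T$.

On a face $F$ of dimension $j\ge1$, write $Q=\delta\sum x_i^D+P_F$ with $\deg P_F<D$. Sums, gradients and monomials refer to the free coordinates. The divergence theorem gives
$$(j+|\alpha|+kD)\int_Fx^\alpha Q^k=\sum_i\int_{F\cap\{x_i=1\}}x^\alpha Q^k+k\int_Fx^\alpha(DP_F-x\cdot\nabla P_F)Q^{k-1}.$$
Use this identity when $|\alpha|\le dD$. Otherwise some $\alpha_i\ge D$, and with $v=x^\alpha/x_i^{D-1}$ we use
$$\delta D\int_Fx^\alpha Q^k=\frac1{k+1}\Big(\int_F\partial_i(vQ^{k+1})-\int_F(\partial_iv)Q^{k+1}\Big)-\int_Fv(\partial_iP_F)Q^k .$$
The first integral on the right is a difference of integrals over two facets. At vertices we evaluate directly.

Put $w=|\alpha|+kD$. Both identities strictly decrease $(j,w,|\alpha|)$ lexicographically. They preserve the conditions $|\alpha|\le(d+1)D$ and $w+j\le TD+d$. We obtain a nonsingular triangular rational system with $D^{O(d)}T$ unknowns, which can be solved in polynomial time.

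**The differential equation.** The function
$$G(z)=\int_{[0,1]^d}\frac{dx}{z-Q}$$
is holomorphic off $[-K,-1]$ and equals $\sum_kc_kz^{-k-1}$ for $|z|>K$. The cube is a relative cycle. By Proposition 6, the continuations of $G$ span a Hodge space $W$ of size $N=D^{O(d)}$. By Theorem 4, $W$ is the solution space of an operator of order $r\le N$ with polynomial coefficients of degree at most $E\lesssim1$.

Any operator $\mathcal M$ within these bounds maps $W$ to zero or onto a Hodge space of size $2N+E$. By Corollary 5(b), there is $T\lesssim1$ such that
$$\mathcal MG=0\iff\mathcal MG=O(z^{-T})\text{ at infinity}.$$
The condition on the right is a rational linear system built from the moments. Solve it for orders $1,2,\dots$ until a nonzero solution appears. Every annihilator of $G$ annihilates $W$, so this solution is a multiple of $\mathcal L$ by a polynomial. Enlarge $S$ to the roots of that polynomial, which can be approximated in polynomial time.

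**Integration.** Choose a rational $a\in[0,1]$ such that the line $z(t)=a+(i-1)t$ has distance at least $\eta$ from $S$, with $1/\eta\lesssim1$. On this line $|G|\le2$. Cauchy's formula and conjugation symmetry give
$$\int e^Q=\frac1\pi\operatorname{Im}\int_0^\infty e^{z(t)}G(z(t))\,z'(t)\,dt .$$
We may truncate at $t_1=q+5$.

Start at $t_0=4K+t_1$. There the moment series converges geometrically, and it gives $G,\dots,G^{(r-1)}$ to any polynomial number of bits. Move towards $t=0$ by dyadic steps whose length is at most, and comparable to,
$$h(z)=\min\{\operatorname{dist}(z,S),t_0\}/(8\Lambda).$$
Shorten the steps to land on $t_1$ and $0$, and to have length at most 1 when $t\le t_1$. The number of steps is polynomial, because
$$\int_0^{t_0}\frac{dt}{\operatorname{dist}(z(t),S)}\le\sum_{s\in S}\int_0^{t_0}\frac{dt}{|z(t)-s|}=O\big(|S|\log(2+t_0/\eta)\big).$$

By Corollary 5(a), $J_h$ of any solution grows by a factor of at most $e^2$ on $\mathbb D(z,2h)$. So the Taylor series of the vector $(h^ig^{(i)})$ converges at the next point like $2^{-j}$. Its coefficients solve a triangular linear system.

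Since $|\log h|$ is polynomial, each transition matrix for $(g,\dots,g^{(r-1)})$ has norm at most $2^{\mathrm{poly}}$. Each is computable to polynomially many bits in polynomial time. A product of polynomially many such matrices loses only polynomially many bits. Finally, integrate the Taylor polynomials of $e^zG(z)$ over the steps with $t\le t_1$. ∎

## 5. Proof of Theorem 1

**Local models.** Let $k$ be the largest power of two with $km\le n^{1/d}$. Divide the cube into $k^d$ cells of side $h=1/k\le2mn^{-1/d}$. On the cell with lowest corner $x_0$, interpolate at the points $x_0+h\alpha/m$, $|\alpha|<m$, by Newton's forward-difference formula
$$g(x_0+ht/m)=\sum_{|\alpha|<m}\binom t\alpha\Delta^\alpha f(x_0),\qquad t\in[0,m]^d .$$
This uses at most $n$ points in total. The formula reproduces polynomials of degree less than $m$, and its sup-norm operator norm is at most $\sum_{j<m}(2md)^j/j!\le(2ed)^m$. The Taylor remainder on a cell is at most $B(dh)^m/m!$.

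If all observed values vanish, then $g=0$, and we output $\hat L=0$ and the uniform distribution. Otherwise choose a power of two $\beta\le4B$ that bounds their moduli. Round them to multiples of $\beta2^{-p}$, where $p=\lceil m\log_22n\rceil$. Then $g=\beta P$, where $P$ is piecewise polynomial with rational coefficients of bit size polynomial in $m,d,p$, and
$$\|f-g\|_\infty\le(Cd^2)^mBn^{-m/d}.$$
We have $|L_f-L_g|\le\|f-g\|_\infty$ and $\|\log(\pi_f/\pi_g)\|_\infty\le2\|f-g\|_\infty$. It remains to treat the mixture $\pi_g$.

**Weights.** Bisect the cube repeatedly, cycling through the coordinates. The cells form one level of the resulting tree. For a box $I$ in the tree, put
$$\varphi_\beta(I)=\beta^{-1}\log\Big(|I|^{-1}\int_Ie^{\beta P}\Big).$$
We compute this to within $2^{-q}$ at a cost independent of $\beta$.

Let $K\ge2$ bound $|P|$ and $\sum|\partial_iP|$ on all cells. As $\beta$ increases, $\varphi_\beta(I)$ increases from the mean of $P$ on $I$ to its supremum. By Hoeffding's lemma it is within $\beta K^2/2$ of the mean. For $\beta\ge1$ it is within $\beta^{-1}(1+d\log(kK\beta))$ of the supremum, as one sees by integrating over a small box at a maximizer. So, at the cost of an error $2^{-q-1}$, we may replace $\beta$ by the nearest $\beta'\in[2^{-b},2^b]$, where $b=O(q+\log(dkK))$.

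For a box inside a cell, rescale and apply Theorem 2 with $D=m$; the case $m=1$ is trivial. For a larger box with children $I',I''$, use
$$\varphi_{\beta'}(I)=\frac1{\beta'}\log\frac{e^{\beta'\varphi_{\beta'}(I')}+e^{\beta'\varphi_{\beta'}(I'')}}2 ,$$
factoring out the larger exponential. This rule is 1-Lipschitz in the maximum norm, so rounding errors only add along the depth of the tree. Preprocessing stores the approximations $\hat\varphi$ for the cells and their ancestors. Output $\hat L=\beta\hat\varphi([0,1]^d)$.

**Sampling.** Descend from the root, choosing $I'$ over $I''$ with log-odds $\beta(\hat\varphi(I')-\hat\varphi(I''))$. Below the cells, compute these values when needed. After $J=d\lceil p+\log_2(kK)\rceil$ levels, output a uniform point of the current box.

With exact values, each final box would receive its $\pi_g$-probability. Each choice changes a log-probability by at most $2\beta2^{-q}$, and $g$ oscillates by at most $\beta2^{-p}$ on a final box. With $q=p+\lceil\log_22J\rceil$,
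$$|\hat L-L_g|+\|\log(\hat\pi/\pi_g)\|_\infty\le3\beta2^{-p}\le12Bn^{-m}.$$
Preprocessing calls Theorem 2 once per cell, and each sample calls it at most $2J$ times. This proves (a).

**Unknown smoothness.** If $n<(3d)^d$, take $g=0$. Otherwise let $s=\lfloor n^{1/d}/(3d)\rfloor$. In each coordinate put $x=(1+\cos\vartheta)/2$ and apply the discrete de la Vallée Poussin operator
$$u\mapsto\frac1{4s}\sum_{j=0}^{4s-1}u(\vartheta_j)\,(2F_{2s}-F_s)(\vartheta-\vartheta_j),\qquad\vartheta_j=\frac{\pi j}{2s},$$
where $F_s(\vartheta)=\sum_{|l|<s}(1-|l|/s)e^{il\vartheta}\ge0$. It has norm at most 3 and reproduces polynomials of degree at most $s$. Its values are polynomials in $x$ of degree less than $2s$.

The tensor product uses $(2s+1)^d\le n$ points and has total degree less than $D=2sd$, so $D^d\le n$. By Jackson's theorem its error is at most $C_{m,d}\|f\|_{C^m}s^{-m}$ for every $m$. Rounding the nodes, and the values and coefficients in units of $\beta$, to polynomially many bits adds at most $C_d\|f\|_{C^1}2^{-n}$. Now run the preceding algorithm with one cell and $p=n$. This proves (b). ∎

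**Remark.** As in [6], the mixture can also serve as a proposal when further exact evaluations of $f$ are available. If $\mathrm{err}\le\varepsilon\le1$, then $\pi_f/\hat\pi\in[e^{-\varepsilon},e^\varepsilon]$. By Doeblin's condition, $t$ independent Metropolis–Hastings steps have total variation error at most $\varepsilon^t$. Importance sampling with $t$ draws estimates $L_f$ with root mean square error $O(\varepsilon/\sqrt t)$.

## 6. Proof of Theorem 3

Let $W$ be a Hodge space of size $N$. For $g$ without zeros on a segment $I$, put $\operatorname{Var}_I(g)=\int_I|d\arg g|$. We show that $\operatorname{Var}_I(g)\lesssim1$ for $g\in W$ and $I\subset U$. Reducing to Wronskians and decomposing into discs and annuli are established techniques; see [3, 11]. The new input is Theorem 4.

**Lemma 7.** Let $w$ be the Wronskian of any independent $g_1,\dots,g_k\in W$. If $\mathbb D(z_0,8t)\subset U$, then
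$$\log\frac{\sup_{\mathbb D(z_0,4t)}|w|}{\sup_{\mathbb D(z_0,t)}|w|}\lesssim1 .$$

*Proof.* Rescale so that $t=1$. Choose a circle about $z_0$ of radius in $[5,6]$, and a segment joining it to a point $z_1\in\mathbb D(z_0,\frac12)$. Since $|S|\lesssim1$, both can be kept at distance $\eta$ from $S$, with $1/\eta\lesssim1$.

Take the basis $e_i=(z-z_1)^i+O((z-z_1)^r)$, $0\le i<r$, of $W$. Corollary 5(a) and the maximum principle give $|e_i|\le e^A$ on $\mathbb D(z_0,5)$, with $A\lesssim1$. Normalize the Plücker coordinates $p_J$ of $g_1\wedge\dots\wedge g_k$ in this basis by $\max|p_J|=1$. Then $\log|w|\lesssim1$ on $\mathbb D(z_0,4)$. It remains to find one point where $w$ is not too small.

The function
$$x\mapsto\max_J\Big(\log|p_J|-x\sum_{i\in J}i\Big)$$
is convex and has at most $r^2$ linear pieces. Given $M\ge2$, there are therefore $x\in[M,2r^2M]$ and a set $J$ that attains the maximum throughout $[x-M,x+M]$.

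Put $s=e^{-x}$ and $\tilde e_i(u)=s^{-i}e_i(z_1+su)$. By Cramer's rule, the rescaled span of $g_1,\dots,g_k$ has a basis
$$f_i=\tilde e_i+\sum_{j\notin J}c_{ij}\tilde e_j\quad(i\in J),\qquad c_{ij}=\pm\frac{p_{(J\setminus\{i\})\cup\{j\}}}{p_J}e^{-x(j-i)} .$$
The last expression has modulus at most 1 also at $x\pm M$. Since $j\ne i$, it follows that $|c_{ij}|\le e^{-M}$. Moreover $|\tilde e_i(u)-u^i|\le2^{r+1}e^{A-M}$ for $|u|\le2$.

The Wronskian of $(u^i)_{i\in J}$ at $u=1$ is a Vandermonde determinant, hence a nonzero integer. So for a suitable $M\lesssim1$, the Wronskian of the $f_i$ has modulus at least $\frac12$ there. Undoing the scaling gives
$$|w(z_1+s)|\ge\tfrac12|p_J|\,s^{\sum_{i\in J}i}\ge\tfrac12s^{r^2}.$$
Since $r^2x\lesssim1$, the lemma follows. ∎

By Jensen's formula and the Borel–Carathéodory inequality, Lemma 7 implies that on $\mathbb D(z_0,t)$,
$$\Big|\frac{w'}w-\sum_\zeta\frac1{z-\zeta}\Big|\lesssim\frac1t ,$$
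where the sum is over $\lesssim1$ zeros. A linear factor varies in argument by at most $\pi$ on a segment. Hence
$$\operatorname{Var}_I(w)\lesssim1\quad(I\subset\mathbb D(z_0,t)),\qquad\iint_{\mathbb D(z_0,t)}|w'/w|\lesssim t. \tag{5}$$

**Lemma 8.** Suppose $\{a<|z-\sigma|<b\}\subset U$ and $b\ge100a>0$. Then $\operatorname{Var}_I(g)\lesssim1$ for $g\in W$ and segments $I\subset\{8a<|z-\sigma|<b/8\}$.

*Proof.* Take $\sigma=0$. Refine the composition series of $W$ to a complete flag invariant under the monodromy around the annulus. Let $\gamma_k$ and $w_k$ be the corresponding adapted wedges and Wronskians. For each $k$ we have $w_k=z^\alpha\phi$, with $\phi$ single-valued and $0\le\operatorname{Re}\alpha<1$.

The core circle has hyperbolic length at most $2\pi^2/\log(b/a)$. Around it, $\log\|\gamma_k\|$ changes by $-2\pi\operatorname{Im}\alpha$. So (2) gives
$$|\operatorname{Im}\alpha|\log(b/a)\lesssim1. \tag{6}$$

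By (5), there are circles with radii in $[2a,4a]$ and $[b/4,b/2]$ on which $\oint|\phi'/\phi||dz|\lesssim1$. Thus $\phi$ has $\lesssim1$ zeros $\zeta$ between them, and its winding number $\ell$ on the inner circle has $|\ell|\lesssim1$. Cauchy's formula for $\phi'/\phi$ gives, on $I$,
$$\Big|\frac{w_k'}{w_k}-\sum_\zeta\frac1{z-\zeta}-\frac{\ell+\alpha}z\Big|\lesssim\frac1b+\frac a{|z|^2}.$$
The integral of $1/b+a/|z|^2$ along $I$ is $O(1)$. The term $(\ell+\alpha)/z$ contributes at most $\pi(|\ell|+1)+2|\operatorname{Im}\alpha|\log(b/a)$ to the variation of argument. By (6), $\operatorname{Var}_I(w_k)\lesssim1$.

Voorhoeve's Rolle theorem [15] states that $\operatorname{Var}_I(u)\le\operatorname{Var}_I(u')+\pi$ when $u$ and $u'$ are holomorphic and nonvanishing on $I$. Put $y_k=w_k/w_{k-1}$, $f_0=g$ and $f_k=y_k(f_{k-1}/y_k)'$. By (4), $f_r=0$. By continuity of $\operatorname{Var}_I(g)$, we may move $I$ slightly to avoid the zeros and poles of the $w_k$ and the nonzero $f_k$. As long as $f_k\not\equiv0$,
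$$\operatorname{Var}_I(f_{k-1})\le\operatorname{Var}_I(f_k)+2\operatorname{Var}_I(y_k)+\pi .$$
At the first $k$ with $f_k\equiv0$, the function $f_{k-1}$ is a constant multiple of $y_k$. Summing gives $\operatorname{Var}_I(g)\le4\sum_k\operatorname{Var}_I(w_k)+\pi r\lesssim1$. ∎

**Proposition 9.** If a branch of $g\in W$ has no zeros on a compact segment $I\subset U$, then $\operatorname{Var}_I(g)\lesssim1$.

*Proof.* Cut $I$ into at most $2N$ pieces on which the nearest point $\sigma\in\Sigma$ is constant and $|z-\sigma|$ is monotone. Cut again wherever $|z-\sigma|=10^{\pm1}|\sigma'-\sigma|$ for some $\sigma'\in\Sigma\setminus\{\sigma\}$. There are $O(N^2)$ pieces.

If $|z-\sigma|$ stays within a factor 10 of some $|\sigma'-\sigma|$, the piece is covered by $O(1)$ discs to which (5) applies with $w=g$. On any other piece, $|z-\sigma|$ ranges over an interval $[x,y]$ with $\{x/10<|z-\sigma|<10y\}\subset U$, and Lemma 8 applies. ∎

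*Proof of Theorem 3.* The real critical set of $H$ has $O(D^2)$ components, by the Milnor–Thom bound. Each nonsingular oval encloses a nonempty set of these components, and any two such sets are nested or disjoint. Two ovals enclosing the same set bound an annulus without critical points, so they belong to one family. Hence there are $O(D^2)$ maximal families.

Fix one family whose integral $A(t)=\oint_{o(t)}\omega$ is nonconstant, and a compact interval of its parameter. By Rolle's theorem it suffices to bound the zeros of $A'$ on that interval. The Gelfand–Leray and residue formulas give
$$A'(z)=\frac1{2\pi i}\int_{\Gamma(z)}\frac{d\omega}{H-z},$$
where $\Gamma(z)$ is the Leray tube around the oval. On a thin rectangle around the interval, $\Gamma(z)$ is represented by finitely many fixed cycles, which are homologous on overlaps.

Replace $H$ by $Q=H+\delta(x_1^D+x_2^D)$. The cycles and the homologies are compact, so they persist for small $\delta$. We obtain holomorphic functions $g_\delta$ on the rectangle that converge uniformly to $A'$. By Hurwitz's theorem, for small $\delta$ the function $g_\delta$ has at least as many zeros inside the rectangle as $A'$ has on the interval.

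By Proposition 6 with $d=2$, $g_\delta$ belongs to a Hodge space of size $D^{O(1)}$. Move the four sides slightly so that they avoid $\Sigma$ and the zeros of $g_\delta$. Proposition 9 and the argument principle bound the number of zeros inside by $D^{O(1)}$, independently of the interval. Summing over the families proves the theorem. ∎
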